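# Beyond endoscopy for GL(n): Poisson summation and the residual spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first step of Langlands' programme beyond endoscopy is to find the residual spectrum on the geometric side of the trace formula. We study this problem for $\mathrm{GL}_n$ over $\mathbb Q$, for every $n$. Starting from the sum over characteristic polynomials, $n-1$ successive Poisson summations produce one geometric term for each partition of $n$. The term of the rectangular partition $(d^m)$ has a spectral expansion over $\mathrm{GL}_m$, whose cuspidal part recovers the traces of the Speh representations $\mathrm{Speh}(\sigma,d)$, for any test function. In particular, the zero frequency of Frenkel, Langlands and Ngô gives the one-dimensional representations. For test functions that are elliptic at $n$ primes, each rectangular term gives exactly the corresponding part of the discrete spectrum.

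## 1. Introduction

### 1.1. Preface

In [Lu, §4.5], Lu observes that Godement–Jacquet test functions turn the discrete part of the trace formula of $\mathrm{GL}_n$ into a sum of automorphic $L$-functions. Lu points to Langlands' programme beyond endoscopy [La] as the way to exploit such formulas.

That programme meets an obstacle at once. The discrete spectrum consists of the representations $\mathrm{Speh}(\sigma,d)$, where $n=md$ and $\sigma$ is cuspidal on $\mathrm{GL}_m$. For $d>1$ they are not tempered, and they create poles to the right of the point at which one hopes to detect functoriality. They must be found on the geometric side and removed.

Frenkel, Langlands and Ngô [FLN] proposed to apply Poisson summation on the space of characteristic polynomials, and predicted that the zero frequency gives the trivial representation. Altuğ [Al] carried this out for $\mathrm{GL}_2$; see also Cheng [Ch], and Deng and Espinosa [DE] for $\mathrm{GL}_3$. For $\mathrm{GL}_n$, Arthur [Ar2, Ar3] posed the problems of establishing the Poisson formula, isolating the trivial representation, and locating the other residual representations. To our knowledge, no residual representation of dimension greater than one has been located in this way.

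We insert a mirabolic Eisenstein series in the trace formula. This device is due to Jacquet and Zagier [JZ], and was used for $\mathrm{GL}_n$ by Flicker [Fl] and Yang [Ya]; Yang also uses the Fourier expansion along the mirabolic subgroup. In rank one, the link between Poisson summation and the Kuznetsov formula goes back to Rudnick's thesis; see Sakellaridis [Sa]. What we add is a stratification by partitions, and the identification of its rectangular strata with the Speh representations.

### 1.2. Main results

Let $G=\mathrm{GL}_n$ over $\mathbb Q$, with $n\ge2$. It acts on the right on $V=\mathbb Q^n$, which has basis $e_1,\dots,e_n$; put $e=e_n$. Let $K$ be the standard maximal compact subgroup of $G(\mathbb A)$, and put $\Phi(v)=\exp(-\pi\|v_\infty\|^2)1_{\hat{\mathbb Z}^n}(v_{\rm fin})$.

A test function is a function $f\in C_c^\infty(G(\mathbb A))$ that is $K$-finite on both sides. For a representation $\pi$ of $G(\mathbb A)^1$, the trace $\operatorname{tr}\pi(f)$ refers to the restriction of $f$ to $G(\mathbb A)^1$.

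Let $\Gamma_0\subset G(\mathbb Q)$ be the set of matrices with irreducible characteristic polynomial. The regular elliptic part of the trace formula is
$$I_{\rm ell}(f)=\int_{G(\mathbb Q)\backslash G(\mathbb A)^1}\sum_{\gamma\in\Gamma_0}f(x^{-1}\gamma x)\,dx .$$
For $c=(c_1,\dots,c_n)$, let $C(c)$ be the companion matrix with first column $c$ and $1$'s just above the diagonal. Put
$$\theta_s(c)=\int_{G(\mathbb A)}f(x^{-1}C(c)x)\,\Phi(ex)|\det x|^s\,dx,\qquad Z_{\rm ell}(s)=\sum_{C(c)\in\Gamma_0}\theta_s(c).$$
The unramified local factors of $\theta_s$ are Yun's zeta functions of orders [Yu]. The function $Z_{\rm ell}$ is meromorphic, with at most a simple pole at $s=1$, of residue $I_{\rm ell}(f)$ (§3.2).

For $0\le r\le n$, we use the following objects:

- $E_r$ is the span of the last $r$ basis vectors;
- $N_r$ is the unipotent radical of the standard parabolic subgroup of type $(n-r,1,\dots,1)$;
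- $P_r=\mathrm{GL}_{n-r}\ltimes N_r$, so that $P_1$ is the mirabolic subgroup;
- $\psi_r(u)=\psi\big(\sum_{i>n-r}u_{i,i+1}\big)$ on $N_r(\mathbb A)$, where $\psi$ is the standard character of $\mathbb A/\mathbb Q$.

For $r\ge1$ and $\gamma\in G(\mathbb Q)$, put
$$W_0=0,\qquad W_i=E_r+E_r\gamma^{-1}+\dots+E_r\gamma^{1-i}.$$
Let $\Gamma_r$ be the set of $\gamma$ with $W_n=V$. For such $\gamma$, the numbers $\dim W_i/W_{i-1}$ are non-increasing. They are the column lengths of a partition $\lambda$ of $n$ with $r$ parts. (These parts are Brunovský's controllability indices [Bv].) This defines a decomposition $\Gamma_r=\bigsqcup\Gamma_\lambda$ over the partitions with $r$ parts.

**Definition.** For a partition $\lambda$ of $n$ with $r$ parts, put
$$Z_\lambda(s)=\int_{P_r(\mathbb Q)\backslash G(\mathbb A)}\ \sum_{\gamma\in N_r(\mathbb Q)\backslash\Gamma_\lambda}\ \int_{N_r(\mathbb A)}f(x^{-1}u\gamma x)\psi_r(u)\,du\ \Phi(ex)|\det x|^s\,dx .$$

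**Theorem 1.1** (Poisson summation, §3.2). *For $\operatorname{Re}s>2n$, a sequence of $n-1$ Poisson summations gives the identity of absolutely convergent expressions*
$$Z_{\rm ell}(s)+\sum_{r=1}^nC_r(s)=\sum_{\lambda\vdash n}Z_\lambda(s).$$
*The terms $C_r$, defined in §3.2, complete each sum before Poisson summation is applied. They involve only matrices with reducible characteristic polynomial. They vanish if $f$ is supported on regular elliptic elements at one prime.*

*The first summation is*
$$\sum_{c\in\mathbb Q^{n-1}\times\mathbb Q^\times}\theta_s(c)=\sum_{c_n\in\mathbb Q^\times}\ \sum_{\xi\in\mathbb Q^{n-1}}\hat\theta_s(\xi,c_n),$$
*where the Fourier transform is taken in $c_1,\dots,c_{n-1}$. Its part $\xi=0$ is $Z_{(n)}(s)$.*

Now let $n=md$, and let $(d^m)$ be the partition with $m$ parts equal to $d$. Let $S\ni\infty$ be a finite set of places outside which $f$ is the unit of the Hecke algebra. Write $L^S(s)=L^S(s,\sigma\times\sigma^\vee)$, and let $L^{S,*}(1)$ be its leading coefficient at $s=1$.

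**Theorem 1.2** (spectral expansion, §§4.3 and 5.3). *Let $f$ be any test function.*

1. *The function $Z_{(d^m)}$ extends holomorphically to $\operatorname{Re}s>1$. There it equals $\int Z_\sigma(s)\,d\sigma$, an absolutely convergent integral over the generic automorphic spectrum of $\mathrm{GL}_m$. For factorizable $f$,*
$$Z_\sigma(s)=c_S\,\frac{L^S(ds)}{L^{S,*}(1)}\prod_{j=1}^{d-1}\frac{L^S(js)}{L^S(js+1)}\prod_{v\in S}Z_{\sigma_v}(s).\tag{1.1}$$
*The constant $c_S$ is that of (2.1). The local term $Z_{\sigma_v}(s)$ depends only on the action of $f_v$ on the representation induced from $\sigma_v|\cdot|^{s(d-1)/2}\otimes\dots\otimes\sigma_v|\cdot|^{s(1-d)/2}$.*

2. *Let $Z^{\rm cusp}_{(d^m)}$ be the part of the integral over cuspidal $\sigma$. Then*
$$\lim_{s\to1^+}(s-1)Z^{\rm cusp}_{(d^m)}(s)=\sum_{\sigma\in\Pi_{\rm cusp}(\mathrm{GL}_m(\mathbb A)^1)}\operatorname{tr}\mathrm{Speh}(\sigma,d)(f).\tag{1.2}$$

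When $m=1$, every $\sigma$ is cuspidal. This gives the prediction of [FLN] for $\mathrm{GL}_n$, with no local hypothesis.

**Corollary 1.3.** *For every test function, the zero frequency gives the one-dimensional representations:*
$$\lim_{s\to1^+}(s-1)\sum_{c_n}\hat\theta_s(0,c_n)=\sum_\chi\operatorname{tr}(\chi\circ\det)(f).$$
*Here $\chi$ runs over the characters of $\mathbb Q^\times\backslash\mathbb A^1$, and the left side is continued to $\operatorname{Re}s>1$.*

A local function $f_p$ is *cuspidal* if its trace vanishes on all representations induced from proper parabolic subgroups.

**Theorem 1.4** (isolation of the residual spectrum, §5.3).

1. *Suppose that $f$ is cuspidal at $m$ primes. Then the limit $I_{(d^m)}(f)=\lim_{s\to1^+}(s-1)Z_{(d^m)}(s)$ exists and equals the right side of (1.2).*

2. *Suppose that $f$ is supported on regular elliptic elements at $n$ primes. Then the sum of the non-rectangular $Z_\lambda$ extends to $\operatorname{Re}s>1$, and is $o((s-1)^{-1})$ as $s\to1^+$. Moreover,*
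$$I_{\rm ell}(f)-\sum_{md=n,\ d>1}I_{(d^m)}(f)=I_{(1^n)}(f)=\operatorname{tr}R_{\rm cusp}(f),$$
*where $R_{\rm cusp}$ is the representation on cusp forms.*

These hypotheses exclude no value of $d$, because $\mathrm{Speh}(\sigma_p,d)$ is elliptic when $\sigma_p$ is supercuspidal.

**Scope.** Our decomposition is not a partition of the set of frequencies $\xi$, as proposed in [Ar3]. The nonzero frequencies are instead subjected to further Poisson summations. We do not expand the non-rectangular terms individually. Without local hypotheses, we do not study the Eisenstein part of $Z_{(d^m)}$ at $s=1$. The proofs use the known spectral theory of $\mathrm{GL}_n$, and give no new bound towards the Ramanujan conjecture.

### 1.3. Plan of the article

Section 2 fixes notation and states the results that we quote. Section 3 proves Theorem 1.1 and descends the rectangular terms to $\mathrm{GL}_m$. Section 4 gives their spectral expansion. Section 5 computes the limit at $s=1$, first locally and then globally.

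## 2. Preliminaries

### 2.1. Notation and normalization of measures

Write $[H]=H(\mathbb Q)\backslash H(\mathbb A)$. For unipotent $H$ we give $[H]$ volume $1$, and we give $K$ volume $1$. Fix a Haar measure on $G(\mathbb A)$, and write $dx=dx^1\,d^\times|\det x|$.

When $n=md$, put $G'=\mathrm{GL}_m$. Let $N'$ be its upper unipotent subgroup, and let $K',e',\Phi'$ be the analogues of $K,e,\Phi$. Split $V=V_1\oplus\dots\oplus V_d$ into consecutive blocks of size $m$, so that $V_d=E_m$. Let $Q=LN_Q$ be the corresponding standard parabolic subgroup, with $L=G'^d$.

Normalize the measure on $G'(\mathbb A)$ so that $dx=dp\,dv\,dk$ for $x=pvk$. Factor all measures compatibly with this formula, and enlarge $S$ so that integral points have volume $1$ outside $S$. Put
$$\rho=\Big(\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2\Big),\qquad |p|^\mu=\prod_i|\det p_i|^{\mu_i}\quad(p\in L,\ \mu\in\mathbb C^d).$$
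Then $\delta_Q^{1/2}(p)=|p|^{m\rho}$.

By linearity we may take $f$ factorizable. As $\Phi$ is $K$-invariant, we may also average $f$ under conjugation by $K$. We assume both from now on. Implied constants may depend on $f$, but never on $\sigma$.

### 2.2. Reminder on the automorphic spectrum

The generic part of $L^2([G'])$ is a direct integral, with Plancherel measure $d\sigma$, of representations $\sigma=\sigma_1\times\dots\times\sigma_k$ with each $\sigma_i$ unitary cuspidal. On a cuspidal line $\sigma|\det|^{i\tau}$, the measure is $d\tau/2\pi$. The rest of the spectrum has no Whittaker coefficient.

Let $\|\sigma\|$ be the norm of the infinitesimal character. Below, $\sigma$ always contains a $K'$-type from a fixed finite set, which also bounds its level. On this set of $\sigma$, the function $(1+\|\sigma\|)^{-A}$ is integrable for large $A$ [Do].

Let $I(\sigma,\mu)$ be the representation induced, with normalization, from $\sigma^{\otimes d}\otimes|p|^\mu$. We realize it on $K$-finite functions on $K$, a space that does not depend on $\mu$. We use the following facts.

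**(S1)** [LRS, MS, MW1] Each $\sigma_v$ is irreducibly induced from a tempered representation twisted by real exponents $\nu$. These satisfy $|\nu_i|\le\vartheta=\frac12-\frac1{m^2+1}$, and $-\nu$ is a permutation of $\nu$.

Hence a local intertwining integral on $I(\sigma_v,\mu)$ converges if $\operatorname{Re}(\mu_i-\mu_j)>2\vartheta$ for each pair $i<j$ that it reverses. The longest one on $I(\sigma_v,\rho)$ has irreducible unitary image $\mathrm{Speh}(\sigma_v,d)$. If $\sigma_v=\tau_1\times\tau_2$ with $\tau_1,\tau_2$ unitary, then $\mathrm{Speh}(\sigma_v,d)=\mathrm{Speh}(\tau_1,d)\times\mathrm{Speh}(\tau_2,d)$.

**(S2)** [MW1] The discrete spectrum of $G(\mathbb A)^1$ is the sum, without multiplicity, of the representations $\mathrm{Speh}(\sigma,d)=\bigotimes_v\mathrm{Speh}(\sigma_v,d)$ with $\sigma$ cuspidal. They are not generic for $d>1$.

The constant term along $Q$ identifies $\mathrm{Speh}(\sigma,d)$ with the subspace of $I(\sigma,-\rho)$ orthogonal to the kernel of $I(\sigma,\rho)\to\mathrm{Speh}(\sigma,d)$. The constant term of type $(n-r,r)$ vanishes unless $r=jm$. In that case it transforms under $\mathrm{GL}_r$ by a twist of $\mathrm{Speh}(\sigma,j)$.

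**(S3)** [Ar1, Theorem 7.1] If $f$ is supported on regular elliptic elements at two primes, then $I_{\rm ell}(f)$ is the trace of $f$ on the discrete spectrum. The discrete terms attached to proper Levi subgroups vanish here, since unitary induction is irreducible for $\mathrm{GL}_n$.

### 2.3. Reminder on Rankin–Selberg integrals

For $\varphi\in\sigma$, let $W_\varphi$ be the Whittaker coefficient of the corresponding cusp form or Eisenstein series. For $\operatorname{Re}z>1$, define an operator $b(z)$ on $K'$-finite vectors by
$$\langle b(z)\varphi,\varphi'\rangle=\int_{N'(\mathbb A)\backslash G'(\mathbb A)}W_\varphi(y)\overline{W_{\varphi'}(y)}\,\Phi'(e'y)|\det y|^z\,dy .$$
It commutes with $K'$. For cuspidal $\sigma$, its residue at $z=1$ is the identity.

The local integrals converge for $\operatorname{Re}z>2\vartheta$. At $z=1$ they are invariant inner products [Be, Ba]. They therefore define local operators $b_v(z)$, which we normalize by $b_v(1)=1$. On vectors unramified outside $S$, and for almost every $\sigma$,
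$$b(z)=c_S\,\frac{L^S(z)}{L^{S,*}(1)}\bigotimes_{v\in S}b_v(z).\tag{2.1}$$
The constant $c_S$ depends only on $S$ and the block sizes of $\sigma$. This is due to Jacquet and Shalika for cuspidal $\sigma$; see [BCZ, §8.1] for Eisenstein series.

The convexity bound, and Brumley's polynomial lower bounds on the line $\operatorname{Re}z=1$ and for residues [Br], give some $a$ such that
$$|L^S(s)/L^{S,*}(1)|\ll(s-1)^{-k}(1+\|\sigma\|)^a\qquad(1<s\le2).\tag{2.2}$$
Only the $k$ diagonal factors contribute to the pole. Indeed, a pair $\sigma_j=\sigma_i|\det|^{it}$ with small $t\neq0$ contributes $|t|/|s-1+it|\le1$, up to a polynomial factor. The same results give a polynomial bound in $\|\sigma\|$, locally uniformly in $\operatorname{Re}s>1$.

Finally, we use Bernstein's theorem [Be]. If $\pi$ is an irreducible representation of $\mathrm{GL}_n(\mathbb Q_p)$, every $P_1(\mathbb Q_p)$-invariant bilinear form on $\pi\times\pi^\vee$ is a multiple of the canonical one.

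## 3. Geometric analysis

### 3.1. Convergence

The group $N_r$ preserves $E_r$ and acts trivially on $V/E_r$. So the flag $(W_i)$ is unchanged when $\gamma$ is replaced by $u\gamma$ with $u\in N_r(\mathbb Q)$. Thus $\Gamma_r$ and its strata $\Gamma_\lambda$ are stable under this operation, and under conjugation by $P_r(\mathbb Q)$. We also have $\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_n=G(\mathbb Q)$.

Let $j\in\{r-1,r\}$. Let $\Gamma\subset\Gamma_r$ be stable under conjugation by $P_r(\mathbb Q)$ and left multiplication by $N_j(\mathbb Q)$. Put
$$Z(\Gamma,r,j)=\int_{P_r(\mathbb Q)\backslash G(\mathbb A)}\ \sum_{\gamma\in N_j(\mathbb Q)\backslash\Gamma}\Big(\int_{N_j(\mathbb A)}f(x^{-1}u\gamma x)\psi_r(u)\,du\Big)\Phi(ex)|\det x|^s\,dx .$$

**Lemma 3.1.** *The sum and the outer integral converge absolutely for $\operatorname{Re}s>2n$.*

*Proof.* We write the outer integral as an integral over $x\in[G]$ of a sum over $\delta\in P_r(\mathbb Q)\backslash G(\mathbb Q)$.

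Attach to $x$ the lattice $\Lambda=\{v\in V:vx_{\rm fin}\in\hat{\mathbb Z}^n\}$, with norm $\|vx_\infty\|$. Its covolume is $D=|\det x|$. Subquotients of $V$ inherit a lattice and a norm.

Let $\kappa$ denote the last successive minimum. We have $\kappa(\Lambda)\ll\kappa(\Lambda')+\kappa(\Lambda/\Lambda')$ for a primitive sublattice $\Lambda'$. A lattice of rank $l$ with $\kappa\ll R$ has $O(R^l/\mathrm{covol})$ points of norm $O(R)$.

A coset $\delta$ amounts to a sequence of nonzero vectors $v_1\in V$, $v_2\in V/\langle v_1\rangle$, and so on up to $v_r$. Here $v_i$ is the class of $e_{n+1-i}\delta$. Put $R=\max\|v_i\|$. Below, $c$ denotes positive integers depending only on $f$.

*Step 1: decay.* Write $\delta x=u_0tk$, with $u_0\in N_r(\mathbb A)$, $k\in K$, and $t=\operatorname{diag}(t_0,t_r,\dots,t_1)$, where $t_0\in\mathrm{GL}_{n-r}(\mathbb A)$. Then $|t_i|_\infty=\|v_i\|$, and the finite part of $t_i$ measures the divisibility of $v_i$.

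For $i<r$, the root subgroup $n_i(\cdot)$ of character $t_{i+1}/t_i$ lies in $N_j$. Multiply $u$ on the left by $u_0n_i(bt_{i+1}/t_i)u_0^{-1}$. This shows that left translation of $f$ by $k^{-1}n_i(b)k$ multiplies the inner integral by $\psi(\pm bt_{i+1}/t_i)$.

So the inner integral vanishes unless the finite part of $t_{i+1}/t_i$ lies in $c^{-1}\hat{\mathbb Z}$. Integration by parts also gains the factor $\prod_i(1+\|v_{i+1}\|/\|v_i\|)^{-A}$.

Combine this with the factor $\Phi(v_1x)$. We find that each $cv_i$ is a lattice vector, and that the contribution of $\delta$ is
$$\ll_A(1+R)^{-A}D^{\operatorname{Re}s}\sum_{f'}\sup_y\sum_{\gamma\in G(\mathbb Q)}|f'(y^{-1}\gamma x)|,\tag{3.1}$$
where $f'$ runs over finitely many derivatives of $f$.

*Step 2: support.* We claim that $\kappa(\Lambda)\ll R$ if $\delta$ contributes. Replacing $x$ by $\delta x$, assume $\delta=1$. By Step 1, $\kappa(\Lambda\cap E_r)\ll R$.

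Suppose $f(x^{-1}u\gamma x)\ne0$. Then $x^{-1}\gamma^{-1}u^{-1}x$ lies in a fixed compact set. The element $\gamma^{-1}u^{-1}$ induces the same maps $W_i/W_{i-1}\to W_{i+1}/W_i$ as $\gamma^{-1}$. These maps are therefore rational and surjective, with bounded norms and denominators.

By induction, every graded piece has $\kappa\ll R$. Since $W_n=V$, the claim follows.

*Step 3: counting.* Fix a dyadic range for $R$, with $\kappa(\Lambda)\ll R$. The lattice in $V/\langle v_1,\dots,v_{i-1}\rangle$ has covolume $\gg DR^{1-i}$. So there are $O(R^n/D)$ choices for each $v_i$.

The sum over $\gamma$ in (3.1) is bounded by a constant times the number of $\gamma$ with $x^{-1}\gamma x$ in a fixed compact set. Such a $\gamma$ is determined by the images of $n$ independent lattice vectors of norm $O(R)$. So this number is $O((R^n/D)^n)$.

Now sum over dyadic $R\gg D^{1/n}$. The integrand on $[G]$ is $O(D^{\operatorname{Re}s-2n}(1+D)^{-A})$ for every $A$. As $G(\mathbb Q)\backslash G(\mathbb A)^1$ has finite volume, the lemma follows. ∎

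### 3.2. The Poisson summations

*Proof of Theorem 1.1.* Put
$$Y_r=Z(\Gamma_r,r,r-1),\qquad C_r=Z(\Gamma_r\smallsetminus\Gamma_{r-1},r,r-1).$$
Every element of $\Gamma_1$ is conjugate to a unique $C(c)$ by a unique element of $P_1(\mathbb Q)$. This is the case $m=1$ of Lemma 3.2 below. Hence $Y_1=\sum_c\theta_s(c)$ and $Z_{\rm ell}=Z(\Gamma_0,1,0)$, so that $Y_1=Z_{\rm ell}+C_1$.

For $r<n$ we have $N_r=U_r\ltimes N_{r-1}$. Here $U_r\cong\mathbb G_a^{n-r}$ is the part of column $n-r+1$ above the diagonal. In $Y_r$, apply Poisson summation to the sum over the left translates of $\gamma$ by $U_r(\mathbb Q)$.

The zero frequency gives $Z(\Gamma_r,r,r)$, which is the sum of the $Z_\lambda$ with $r$ parts. The nonzero frequencies form a single $P_r(\mathbb Q)$-orbit, and the stabilizer of the frequency $\psi_{r+1}|_{U_r}$ is $P_{r+1}(\mathbb Q)$. So they give $Z(\Gamma_r,r+1,r)=Y_{r+1}-C_{r+1}$.

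All these terms converge by Lemma 3.1. Thus
$$Y_r=\sum_{\lambda\text{ with }r\text{ parts}}Z_\lambda+Y_{r+1}-C_{r+1}.$$
Since $N_{n-1}=N_n$, we have $Y_n=Z_{(1^n)}$. Summing over $r$ gives the identity.

For $r=1$, the group $U_1$ acts on the matrices $C(c)$ by translating $c_1,\dots,c_{n-1}$. So the first step is the stated Poisson formula.

Finally, an element $\gamma\in\Gamma_r\smallsetminus\Gamma_{r-1}$ preserves a nonzero proper subspace containing $E_{r-1}$. So does $u\gamma$ for $u\in N_{r-1}(\mathbb A)$. Hence $u\gamma$ is not regular elliptic at any place, which gives the vanishing of $C_r$. ∎

We also justify the assertion of §1.2 about $Z_{\rm ell}$. We have
$$Z(\Gamma_0,1,0)=\int_{G(\mathbb Q)\backslash G(\mathbb A)^1}\sum_{\gamma\in\Gamma_0}f(x^{-1}\gamma x)\,E(x,s)\,dx,$$
$$E(x,s)=\int_0^\infty\sum_{v\neq0}\Phi(\tau^{1/n}vx)\,\tau^s\,d^\times\tau .$$
The sum over $\Gamma_0$ has compact support, by reduction theory. The Eisenstein series $E$ is holomorphic away from $s=0,1$, and has residue $\int\Phi=1$ at $s=1$.

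### 3.3. Descent of the rectangular terms

Let $\lambda=(d^m)$ and $E=E_m$. Let $U$ be the unipotent radical of type $(n-m,m)$. Let $H=\mathrm{GL}_{n-m}\ltimes U$ be the pointwise stabilizer of $E$.

Let $\omega$ be the block permutation matrix that sends $V_i$ to $V_{i+1}$ and $V_d$ to $V_1$. For $g\in G'$, put $\omega_g=\operatorname{diag}(1,\dots,1,g)\,\omega$. We have
$$\omega^{-1}\operatorname{diag}(a_1,\dots,a_d)\,\omega=\operatorname{diag}(a_d,a_1,\dots,a_{d-1}).\tag{3.2}$$

**Lemma 3.2.** *The map $(h,u,g)\mapsto h^{-1}u\omega_gh$ is a bijection from $H(\mathbb Q)\times U(\mathbb Q)\times G'(\mathbb Q)$ onto $\Gamma_\lambda$.*

*Proof.* A matrix $\gamma$ has the form $u\omega_g$ exactly when two conditions hold: $V_1\gamma^{-1}=E$, and $\gamma^{-1}$ carries the basis of $V_{i+1}$ to that of $V_i$ modulo $E$. Such a matrix lies in $\Gamma_\lambda$, with $W_i=V_{d-i+1}\oplus\dots\oplus V_d$.

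So we must show that each $\gamma\in\Gamma_\lambda$ admits a unique decomposition of $V$, with bases, that satisfies these conditions and keeps $V_d=E$ with its given basis.

The map $\phi:W_{d-1}\to V/E$ induced by $\gamma^{-1}$ is an isomorphism. It carries $W_i$ onto $W_{i+1}/E$. We are forced to take $V_1=E\gamma$ and $V_{i+1}=\phi^{-1}(V_i\bmod E)$.

By induction, $V_i$ is a complement to $W_{d-i}$ in $W_{d-i+1}$. In particular $V_d=E$. The bases are then transported from that of $E$ by $\phi$. ∎

Define, globally and at each place,
$$F(p)=\int_U\int_{N_Q}f(u\omega pv)\,dv\,du\qquad(p\in L).$$
This function is finite under $K\cap L$ on both sides. Let $h_s$ be the push-forward of $F(p)|p|^{(s+m)\rho}\,dp$ under the product map $L\to G'$, $p\mapsto p_1\cdots p_d$. It is a function on $G'$.

To estimate $h_s$, let $f^+\ge|f_v|$ be a $K_v$-bi-invariant test function, and let $F^+$ be attached to it. Let $\varphi_\nu$ be the spherical function of $G'(\mathbb Q_v)$ with real parameter $\nu$. For real $x$, the Gindikin–Karpelevich formula gives, up to a constant that is $1$ outside $S$,
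$$\int_LF^+(p)|p|^{(x+m)\rho}\prod_i\varphi_\nu(p_i)\,dp=\hat f^+(\nu,x)\prod_{j=1}^{d-1}\prod_{a,b=1}^m\frac{\zeta_v(jx+\nu_a-\nu_b)}{\zeta_v(jx+\nu_a-\nu_b+1)}.\tag{3.3}$$
This holds when the arguments in the numerator are positive. Here $\hat f^+(\nu,x)$ is the spherical transform at the parameter $(\nu_a+x\rho_i)_{i,a}$. Indeed, the left side is the eigenvalue of $f^+$, followed by the intertwining operator of §4.1, on the spherical vector.

Take $\varphi_\nu=1$. It follows that the global $h_s$ is integrable for $\operatorname{Re}s>m$. So are its left and right derivatives, since they come from derivatives of $f$.

Put $K_{h_s}(y,y')=\sum_{g\in G'(\mathbb Q)}h_s(y^{-1}gy')$. We write $\psi$ also for the standard generic character of $N'(\mathbb A)$.

**Proposition 3.3.** *For $\operatorname{Re}s>2n$,*
$$Z_{(d^m)}(s)=\int_{N'(\mathbb Q)\backslash G'(\mathbb A)}\int_{[N']}K_{h_s}(n'y,y)\psi(n')^{-1}dn'\ \Phi'(e'y)|\det y|^{ds}\,dy .$$

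*Proof.* Let $\iota:G'\to L$ be the diagonal embedding, so that $P_m=H\rtimes\iota(N')$. By Lemmas 3.1 and 3.2, we may unfold the sum over $H(\mathbb Q)$:
$$Z_\lambda(s)=\int_{\iota N'(\mathbb Q)\backslash G(\mathbb A)}\int_{[N']}\sum_{g\in G'(\mathbb Q)}\int_{U(\mathbb A)}f(x^{-1}u\omega_{n'g}x)\psi(n')\,du\,dn'\ \Phi(ex)|\det x|^sdx .$$
Let $L'=\{l\in L:l_d=1\}$. Write $x=\iota(y)vlk$ with $v\in N_Q(\mathbb A)$ and $l\in L'(\mathbb A)$. Then $dx=\delta_Q(l)^{-1}dy\,dv\,dl\,dk$ and $\Phi(ex)=\Phi'(e'y)$.

Conjugation by $\iota(y)$ preserves $du$ and replaces $g$ by $y^{-1}gy$. We obtain the formula of the proposition, with $h_s$ replaced by
$$h(g)=\int_{L'}\int_{N_Q}\int_Uf(l^{-1}v^{-1}u\omega_gvl)\,\delta_Q(l)^{-1}|\det l|^s\,du\,dv\,dl .$$

Next we remove $v^{-1}$. Let $v_1$ be the $\mathrm{GL}_{n-m}$-component of $v$. It commutes with $\operatorname{diag}(1,\dots,1,g)$, so
$$v^{-1}u\omega_gv=(v^{-1}uv_1)\,\omega_g\,(\omega^{-1}v_1^{-1}\omega v).$$
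For fixed $v$, the map $u\mapsto v^{-1}uv_1$ preserves the measure on $U$.

The map $v\mapsto\omega^{-1}v_1^{-1}\omega v$ is a measure-preserving bijection of $N_Q$. To see this, note that it acts on each block superdiagonal by $x_i\mapsto x_i-x_{i-1}$, with $x_0=0$, plus a function of the superdiagonals closer to the diagonal. (This is a case of the cross-section theorem of He and Lusztig [HL].)

So $v^{-1}$ may be deleted. Conjugating $u$ and $v$ by $l$ then gives
$$h(g)=\int_{L'}F(p)\,|\det l|^{s+m}\,dl,\qquad p=\omega^{-1}l^{-1}\omega_gl .$$
By (3.2), $p=(gl_1,\ l_1^{-1}l_2,\ \dots,\ l_{d-1}^{-1})$. The map $(g,l)\mapsto p$ is a measure-preserving bijection. It satisfies $p_1\cdots p_d=g$ and $|\det l|=|p|^\rho|\det g|^{-(d-1)/2}$.

Hence $h=h_s$ on elements with $|\det g|=1$, and only these occur in the formula. The same computation with a majorant of $f$, together with (3.3), justifies the interchanges for fixed $y$. ∎

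## 4. Spectral analysis

### 4.1. Local terms

Put
$$Z_{\sigma_v}(s)=\operatorname{tr}\big(b_v(ds)\,\sigma_v(h_{s,v})\big).$$
Let $\mathsf c$ be the cyclic shift $a_1\otimes\dots\otimes a_d\mapsto a_2\otimes\dots\otimes a_d\otimes a_1$. Define
$$M_v(s)\xi(x)=\mathsf c\int_U\xi(\omega^{-1}ux)\,du .$$
By (3.2), this is the standard intertwining operator
$$I(\sigma_v,s\rho)\to I\big(\sigma_v,s(\rho_2,\dots,\rho_d,\rho_1)\big),$$
which moves the first block to the last place. Let $B_v(s)$ act on functions on $K_v$ pointwise, by $1\otimes\dots\otimes1\otimes b_v(ds)$.

**Lemma 4.1.** *For $\operatorname{Re}s>2\vartheta$,*
$$Z_{\sigma_v}(s)=\operatorname{tr}\big(B_v(s)M_v(s)I(\sigma_v,s\rho)(f_v)\big).$$
*If $v\notin S$, then $\sigma_v(h_{s,v})$ is the projector on spherical vectors multiplied by $\prod_{j=1}^{d-1}L_v(js)/L_v(js+1)$.*

*Proof.* The operator $M_v(s)I(f_v)$ has finite rank, and is given by a kernel on $K_v\times K_v$. As $f_v$ is invariant under $K_v$-conjugation, the value of this kernel at every diagonal point is
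$$\mathsf c\int_LF(p)|p|^{(s+m)\rho}\,\sigma_v(p_1)\otimes\dots\otimes\sigma_v(p_d)\,dp .$$
Since $F$ is $K\cap L$-finite, each $\sigma_v(p_i)$ may be compressed to a fixed finite-dimensional space. On that space we use
$$\operatorname{tr}\big((1\otimes\dots\otimes b)\,\mathsf c\,(A_1\otimes\dots\otimes A_d)\big)=\operatorname{tr}(bA_1\cdots A_d).$$
This gives the first assertion. The second is the Gindikin–Karpelevich formula. ∎

### 4.2. Supplementary estimates

**Lemma 4.2.**

1. *At a prime $p$, the functions $b_p(z)$ and $Z_{\sigma_p}(s)$ are holomorphic in the half-plane of real part $>2\vartheta$. On compact subsets they are bounded uniformly in $\sigma$, on fixed $K'$-types.*
2. *For $z$ in a compact subset of $\operatorname{Re}z\ge1$, we have $\|b_\infty(z)\|\ll(1+\|\sigma\|)^a$ on fixed $K'$-types, for some $a$.*
3. *For $s$ in a compact subset of $\operatorname{Re}s\geq1$, we have $Z_{\sigma_\infty}(s)\ll_A(1+\|\sigma\|)^{-A}$ for every $A$.*

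*Proof.* (1) By (S1) and the bound on the level, $\sigma_p$ lies in finitely many compact families of irreducible generic unitary representations. The Jacquet integrals and $I(f_p)$ depend continuously on the parameter. The intertwining and Rankin–Selberg integrals converge locally uniformly in the stated range. The form defining $b_p(1)$ is nondegenerate. So all the operators are jointly continuous, and compactness gives the bound.

(2) By Cauchy–Schwarz and convexity in $z$, it suffices to bound the integral of $|W_\varphi|^2\Phi'|\det|^z$ for a large real $z$.

Write $y=tk$ with $t$ diagonal. Then $|\det y|$ is a monomial in the last entry $t_m$ and the simple roots $\alpha(t)$. Powers of $t_m$ are absorbed by $\Phi'$. Up to a constant, multiplying $W_\varphi(tk)$ by $\alpha(t)$ amounts to differentiating $\varphi$ along $\operatorname{Ad}(k^{-1})X_\alpha$.

The integral is therefore bounded by finitely many integrals at $z=1$, that is, by a Sobolev norm of $\varphi$. On fixed $K'$-types, such a norm is polynomially bounded in $\|\sigma\|$.

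(3) Let $\mathsf e$ be the projector on the relevant $K'$-types; its rank is bounded. We first show that
$$\|\mathsf e\sigma_\infty(y)\mathsf e\|\ll\varphi_\nu(y).\tag{4.1}$$
Realize $\sigma_\infty$ as in (S1). For the $L^2$-norm on functions on $K'_\infty$, the bound follows from the uniform estimate for tempered coefficients in [CHH].

The square of the norm for the invariant inner product is the spectral radius of $\mathsf e\sigma_\infty(y^{-1})\mathsf e\cdot\mathsf e\sigma_\infty(y)\mathsf e$. This radius does not depend on the norm, so it is $O(\varphi_\nu(y^{-1})\varphi_\nu(y))$. Finally $\varphi_\nu(y^{-1})=\varphi_{-\nu}(y)=\varphi_\nu(y)$, which proves (4.1).

By (4.1) and (3.3), the operator $\sigma_\infty(h_{s,\infty})$ is uniformly bounded, because $\operatorname{Re}s\ge1>2\vartheta$. The same holds after applying any power of the Laplacian of $G'(\mathbb R)$ to $h_{s,\infty}$, since this only replaces $f_\infty$ by derivatives.

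On fixed $K'$-types, the eigenvalues of the Laplacian grow like $\|\sigma\|^2$. So $\sigma_\infty(h_{s,\infty})$ decays rapidly, and (2) completes the proof. ∎

### 4.3. The spectral expansion

*Proof of Theorem 1.2(1).* Let $\operatorname{Re}s>2n$. The function $h_s$ is $K'$-finite and has integrable derivatives. So $\|\sigma(h_s)\|$ decays rapidly in $\|\sigma\|$, and the spectral expansion of $K_{h_s}$ converges locally uniformly.

Insert this expansion in Proposition 3.3, and integrate over $[N']$ in both variables. Only generic $\sigma$ remain. By Cauchy–Schwarz, (2.1) and Lemma 4.2, the remaining integral over $N'(\mathbb A)\backslash G'(\mathbb A)$ may be interchanged with the spectral integral. We obtain
$$Z_{(d^m)}(s)=\int\operatorname{tr}\big(b(ds)\sigma(h_s)\big)\,d\sigma .$$
By (2.1) and Lemma 4.1, the integrand is (1.1).

The global factor in (1.1) equals
$$\frac{L^S(s)}{L^{S,*}(1)}\cdot\prod_{j=2}^d\frac{L^S(js)}{L^S((j-1)s+1)} .$$
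For $\operatorname{Re}s\ge1$, all arguments in the second product have real part at least $2$. Since $2\vartheta<1$, that product is uniformly bounded.

By §2.3 and Lemma 4.2, the spectral integral therefore converges locally uniformly in $\operatorname{Re}s>1$. This proves the assertion. ∎

The same estimates give, for $1<s\le2$ and $\sigma=\sigma_1\times\dots\times\sigma_k$,
$$|Z_\sigma(s)|\ll_A(s-1)^{-k}(1+\|\sigma\|)^{-A}\prod_{p\in S\smallsetminus\{\infty\}}|Z_{\sigma_p}(s)|.\tag{4.2}$$

## 5. Identities at $s=1$

At $s=1$ the representation $I(\sigma_v,\rho)$ is reducible. We must show that only its Speh quotient contributes, and then compute the coefficient of that contribution.

### 5.1. Local identity

Put $T_v=B_v(1)M_v(1)$, an endomorphism of the space of $I(\sigma_v,\rho)$.

**Proposition 5.1.** *The operator $T_v$ induces an operator $\bar T_v$ on $\mathrm{Speh}(\sigma_v,d)$, and*
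$$Z_{\sigma_v}(1)=\operatorname{tr}\big(\bar T_v\,\mathrm{Speh}(\sigma_v,d)(f_v)\big).$$
*If $v$ is finite, then $\bar T_v$ is a scalar.*

*Proof.* For $1\le j\le d$, let $R_j$ be the intertwining operator on $I(\sigma_v,\rho)$ that reverses the order of the first $j$ blocks. Let $J_j$ be its kernel. By (S1), these operators converge, and
$$0=J_1\subset J_2\subset\dots\subset J_d,\qquad I(\sigma_v,\rho)/J_d=\mathrm{Speh}(\sigma_v,d).$$
We claim that
$$T_vJ_j\subset J_{j-1}\qquad(2\le j\le d).\tag{5.1}$$

Induce in stages through $\mathrm{GL}_{n-m}\times G'$. The operator $R_{j-1}$ acts pointwise on the first factor, while $B_v(1)$ acts pointwise on the second. Moreover, $R_{j-1}$ depends only on differences of exponents, and
$$(\rho_2,\dots,\rho_d)=(\rho_1-1,\dots,\rho_{d-1}-1).$$
Hence $R_{j-1}B_v(1)=B_v(1)R'_{j-1}$, where $R'_{j-1}$ is the analogous operator on the target of $M_v(1)$.

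The composite $R'_{j-1}M_v(1)$ moves block $1$ to the end and reverses blocks $2,\dots,j$. The same permutation is obtained by first reversing blocks $1,\dots,j$, and then moving block $1$ past blocks $j+1,\dots,d$. Both decompositions are reduced. So $R'_{j-1}M_v(1)$ factors through $R_j$, which proves (5.1).

Each $J_j$ is stable under $I(f_v)$. By (5.1), the finite-rank operator $T_vI(f_v)$ vanishes on every quotient $J_j/J_{j-1}$. So its trace is its trace on $I(\sigma_v,\rho)/J_d$. This gives the formula.

Now let $v$ be finite, and let $\Phi_v$ be an arbitrary Schwartz function. For $\xi\in I(\sigma_v,\rho)$ and $\eta\in I(\sigma_v,-\rho)$, put
$$\mathcal T(\xi,\eta,\Phi_v)=\int_{L'N_Q\,\iota(N')\backslash G}\big\langle M_v(1)\xi(x),\eta(x)\big\rangle_W\,\Phi_v(ex)|\det x|\,dx .$$
Here $\langle\ ,\ \rangle_W$ pairs the first $d-1$ tensor factors by the inner product, and the last by the product of Whittaker functionals. The integrand transforms under $L'$ by $\delta_Q$, so the integral makes sense.

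By the Iwasawa decomposition, $\mathcal T$ is an integral over $K_v$ of Rankin–Selberg integrals at $z=d$. For the standard $\Phi_v$, it is a nonzero multiple of $\langle T_v\xi,\eta\rangle$.

For any $\Phi_v$, the operator that replaces $B_v(1)$ still acts pointwise on the second factor. So the proof of (5.1) applies to it. If we take $\eta$ orthogonal to $J_d$, then $\mathcal T$ descends to a pairing of $\mathrm{Speh}(\sigma_v,d)$ with itself.

This pairing is multiplied by $|\det g|^{-1}$ when $\xi$, $\eta$ and $\Phi_v$ are translated by $g$. For $\Phi_v$ supported away from $0$, Frobenius reciprocity identifies such pairings with $P_1$-invariant pairings. By Bernstein's theorem, $\mathcal T$ is then a multiple of $\langle\xi,\eta\rangle\int\Phi_v$. The same holds for every $\Phi_v$, by dominated convergence. Thus $\bar T_v$ is a scalar. ∎

**Corollary 5.2.** *If $f_p$ is cuspidal and $\sigma$ is not cuspidal, then $Z_{\sigma_p}(s)\ll s-1$ for $1<s\le2$, uniformly in $\sigma$.*

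*Proof.* By (S1), the representation $\mathrm{Speh}(\sigma_p,d)$ is properly induced. So $Z_{\sigma_p}(1)=0$ by Proposition 5.1. Now apply Lemma 4.2(1) and Cauchy's estimate. ∎

### 5.2. Global identity

**Proposition 5.3.** *If $\sigma$ is cuspidal, then $\operatorname{Res}_{s=1}Z_\sigma(s)$ is the trace of $f$ on the representation $\mathrm{Speh}(\sigma,d)$ of $G(\mathbb A)$.*

*Proof.* For $d=1$ this holds because $b(z)$ has residue $1$. Let $d\geq2$. After twisting $\sigma$ and $f$, assume that $\sigma$ is trivial on positive real scalars.

Let $M(w_j,\mu)$ be the global intertwining operator that moves block $j$ to the last place. Put $M(s)=M(w_1,s\rho)$, and let $B(s)$ act pointwise by $1\otimes\dots\otimes b(ds)$. Lemma 4.1 gives
$$Z_\sigma(s)=\operatorname{tr}\big(B(s)M(s)I(\sigma,s\rho)(f)\big).$$

Near $\mu=\rho$, the operator $M(w_1,\mu)$ is the product of holomorphic local operators and the scalar
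$$\prod_{i\ge2}\frac{L^S(\mu_1-\mu_i)}{L^S(\mu_1-\mu_i+1)}.$$
Its only singularity there is a simple pole along $\mu_1-\mu_2=1$.

Put $T=B(1)\operatorname{Res}_{s=1}M(s)$. On vectors unramified outside $S$, it is a multiple of $\bigotimes_{v\in S}T_v$. By Proposition 5.1, it suffices to show that $T$ induces the identity on $\mathrm{Speh}(\sigma,d)$. By (S2), this means that
$$\langle T\xi,\eta\rangle=\langle\xi,\eta\rangle\tag{5.2}$$
for every $\xi$, where $\eta$ is the constant term along $Q$ of a form $\phi\in\mathrm{Speh}(\sigma,d)$. We prove (5.2) by computing a Rankin–Selberg integral in two ways.

*The integral.* Let $\mathfrak a=\mathbb R^d/\mathbb R(1,\dots,1)$, with coordinates $X_i=\log|\det p_i|$. Give it the measure $dX$ whose product with $d(\sum X_i)$ is Lebesgue measure. In the coordinates $X'_i=X_i-X_d$ for $i<d$, we have
$$dX'=d\cdot dX.\tag{5.3}$$

Take $\beta\in C_c^\infty(\mathfrak a)$, and put $\hat\beta(\mu)=\int\beta(X)e^{-\mu(X)}dX$. Choose $\beta$ with $\hat\beta(\rho)\ne0$. View $\xi$ in $I(\sigma,0)$, and form the pseudo-Eisenstein series
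$$\Theta(x)=\sum_{\delta\in Q(\mathbb Q)\backslash G(\mathbb Q)}(\beta\xi)(\delta x).$$
It is rapidly decreasing. Hence
$$\mathcal I(z)=\int_{G(\mathbb Q)\backslash G(\mathbb A)^1}\Theta(x)\overline{\phi(x)}E(x,z)\,dx$$
is meromorphic. Unfolding $\Theta$ gives
$$\operatorname{Res}_{z=1}\mathcal I(z)=\langle\Theta,\phi\rangle=\hat\beta(\rho)\langle\xi,\eta\rangle.\tag{5.4}$$

*Unfolding $E$.* Let $\operatorname{Re}z$ be large. Expand $\phi$ along $U_1,U_2,\dots$ as in §3.2.

By (S2), its $(N_r,\psi_r)$-coefficient $\phi_r$ vanishes for $r\ne m$. Indeed, either the constant term of type $(n-r,r)$ is zero, or it is not generic on $\mathrm{GL}_r$. Therefore
$$\mathcal I(z)=\int_{P_m(\mathbb Q)N_m(\mathbb A)\backslash G(\mathbb A)}\Theta_m(x)\overline{\phi_m(x)}\,\Phi(ex)|\det x|^z\,dx ,$$
where $\Theta_m$ is the $(N_m,\psi_m)$-coefficient of $\Theta$. Convergence follows as in Lemma 3.1, with the rapid decay of $\Theta$ in place of Step 2.

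The constant term of $\Theta$ along $U$ is a sum over $j=1,\dots,d$ of pseudo-Eisenstein series on $\mathrm{GL}_{n-m}\times G'$ [MW2, II.1]. The $j$-th is built from the wave packet $\int\hat\beta(\mu)M(w_j,\mu)\xi\,d\mu$. Its contour may be placed anywhere in the region $\operatorname{Re}(\mu_j-\mu_i)>1$ for $i>j$.

For large $\operatorname{Re}z$, this freedom gives enough decay in all directions of $\mathfrak a$ to unfold the series. Unfolding replaces the constant term of $\phi$ along $U$ by $\eta$. Three integrations then remain, besides that over $K$:

- Integration over the norm-one parts of the first $d-1$ blocks gives inner products.
- Integration over the last block gives $b(dz)$.
- Integration over $X'$, against $\exp\sum_{i<d}(z-\rho_i)X'_i$, is Fourier inversion. It selects the point $\mu=\mu^j(z)$ defined by
$$w_j\mu^j(z)=\big(\rho_1-z,\ \dots,\ \rho_{d-1}-z,\ \rho_d+(d-1)z\big).$$

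Taking (5.3) into account, we obtain
$$\mathcal I(z)=d\sum_{j=1}^d\hat\beta(\mu^j(z))\,\big\langle B(z)M(w_j,\mu^j(z))\xi,\ \eta\big\rangle.\tag{5.5}$$

*The residue.* For $i>j$, the $j$-th coordinate of $\mu^j(z)$ exceeds the $i$-th by $dz-(d-i+1)$. At $z=1$ this equals $i-1$. So the terms with $j\ge2$ are holomorphic at $z=1$.

For $j=1$ we have $\mu^1(1)=\rho$. The difference of the first two coordinates is $dz-(d-1)$, whose derivative is $d$. Along the line $s\rho$, that difference is $s$. Hence
$$\operatorname{Res}_{z=1}M(w_1,\mu^1(z))=d^{-1}\operatorname{Res}_{s=1}M(s).$$
The residue of (5.5) is therefore $\hat\beta(\rho)\langle T\xi,\eta\rangle$. Comparison with (5.4) proves (5.2). ∎

### 5.3. End of the proofs

*Proof of Theorem 1.2(2).* By (4.2) with $k=1$ and Lemma 4.2(1), dominated convergence applies to $(s-1)Z^{\rm cusp}_{(d^m)}(s)$. By Proposition 5.3, the limit is
$$\sum_\sigma\int_{\mathbb R}\operatorname{tr}\big(\mathrm{Speh}(\sigma,d)\otimes|\det|^{i\tau}\big)(f)\,\frac{d\tau}{2\pi},$$
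where $\sigma$ runs over the cuspidal representations trivial on positive real scalars. By Fourier inversion, this is (1.2). The case $m=1$ is Corollary 1.3. ∎

*Proof of Theorem 1.4.* (1) Let $\sigma$ be non-cuspidal, with $k\le m$ blocks. Apply Corollary 5.2 at the $m$ primes where $f$ is cuspidal. Then (4.2) gives
$$Z_\sigma(s)\ll(s-1)^{m-k}(1+\|\sigma\|)^{-A}.$$
So $Z_{(d^m)}-Z^{\rm cusp}_{(d^m)}$ stays bounded as $s\to1^+$. The assertion follows from (1.2).

(2) A function supported on regular elliptic elements is cuspidal. So (1) applies to every divisor $m$ of $n$. By (S2) and (S3),
$$\sum_{md=n}I_{(d^m)}(f)=I_{\rm ell}(f),$$
and the term $d=1$ is $\operatorname{tr}R_{\rm cusp}(f)$.

By Theorem 1.1, the terms $C_r$ vanish. The sum of the non-rectangular terms therefore equals $Z_{\rm ell}-\sum_{md=n}Z_{(d^m)}$. This function is holomorphic in $\operatorname{Re}s>1$, and its product with $s-1$ tends to $0$. ∎
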